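# Thick and localizing subcategories over mod $p$ cochains

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every space $X$ and every prime $p$, we prove that the Balmer spectrum of perfect $C^*(X;\mathbb F_p)$-modules is the homogeneous spectrum of $H^*(X;\mathbb F_p)$. No finiteness hypothesis is needed, and the rational analogue is false. When the cohomology is Noetherian, we also classify all localizing and colocalizing subcategories. This answers a question of Barthel, Castellana, Heard and Valenzuela.

## 1. Introduction

Fix a prime $p$, put $k=\mathbb F_p$, and take cochains and cohomology with coefficients in $k$. The Eilenberg–Moore spectral sequence computes tensor products of modules over the $E_\infty$-ring $C^*X$. Dwyer–Greenlees–Iyengar [DGI] and Shamir [Sh1] identified its target, for suitable bases, with a cellular approximation. Behind this work lie two general questions. When does one $C^*X$-module build another? Where is a tensor product supported?

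For ordinary commutative rings, the answers are given by support. This is due to Hopkins and Neeman in the Noetherian case [Ne1], and to Thomason for perfect complexes in general [Th].

**Previous results.** For cochains, a classification by support was known for particular families of spaces with Noetherian cohomology:

- classifying spaces of finite groups [BCR, BIK1] and compact Lie groups [BG];
- certain iterated spherical fibrations [Sh2];
- classifying spaces of $p$-compact groups [BCHV1] and Kac–Moody groups, and Noetherian $H$-spaces [BCHV2];
- most recently, classifying spaces of all $p$-local compact groups and of groups with a finite model for proper actions [CG].

Barthel, Castellana, Heard and Valenzuela [BCHV2] ask for which spaces with Noetherian cohomology support classifies the localizing subcategories. For connected $p$-good spaces they show that this is equivalent to "Chouinard's condition", part (c) of Theorem B below. They leave the colocalizing classification open even for $S^3\langle3\rangle$. I know of no earlier general result without the Noetherian hypothesis.

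**New results.** Throughout, $\operatorname{Spec}$ denotes the space of homogeneous primes. For a perfect module put $\operatorname{Supp}M=\{\mathfrak p:(\pi_*M)_{\mathfrak p}\ne0\}$.

**Theorem A.** *Let $X$ be any space. Balmer's comparison map*
$$\rho:\operatorname{Spc}(\operatorname{Perf}C^*X)\longrightarrow\operatorname{Spec}H^*X$$
*is a homeomorphism. For perfect $C^*X$-modules $M$ and $N$:*

1. *$\operatorname{Supp}M$ is the zero set of finitely many cohomology classes;*
2. *$N\in\operatorname{thick}(M)$ if and only if $\operatorname{Supp}N\subseteq\operatorname{Supp}M$;*
3. *$\operatorname{Supp}(M\otimes_{C^*X}N)=\operatorname{Supp}M\cap\operatorname{Supp}N$.*

The proof also applies to $p$-profinite spaces, and hence to the mod $p$ étale cochains of any scheme.

For a ring spectrum $R$ with Noetherian homotopy, let $K_{\mathfrak p}$ be the Koszul complex on generators of $\mathfrak p$, localized at $\mathfrak p$. For any module $M$ put
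$$\operatorname{supp}M=\{\mathfrak p:K_{\mathfrak p}\otimes_RM\neq0\},\qquad \operatorname{cosupp}M=\{\mathfrak p:\operatorname{Hom}_R(K_{\mathfrak p},M)\neq0\}.$$

**Theorem B.** *Let $X$ be any space with $H^*X$ Noetherian.*

*(a) Support gives a bijection between localizing subcategories of $C^*X$-modules and subsets of $\operatorname{Spec}H^*X$.*

*(b) Cosupport gives a bijection between colocalizing subcategories and subsets of $\operatorname{Spec}H^*X$.*

*(c) Consider the maps $C^*X\to C^*BE$ that are finite on cohomology, with $E$ an elementary abelian $p$-group. Induction along these maps is jointly conservative, and so is coinduction.*

Thus $N$ is $M$-cellular exactly when $\operatorname{supp}N\subseteq\operatorname{supp}M$. By [BIK2], the telescope conjecture holds for $C^*X$, and the tensor product formula holds for the supports of arbitrary modules.

Theorem A has a consequence that mentions only cohomology. For a map $Y\to X$, put $I(Y)=\ker(H^*X\to H^*Y)$.

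**Corollary C.** *Let $Y_1,Y_2\to X$ be fibrations over any connected space, whose fibres have finite-dimensional total mod $p$ cohomology. Then*
$$\sqrt{I(Y_1\times_XY_2)}=\sqrt{I(Y_1)+I(Y_2)}.$$

Theorem A and Corollary C both fail over $\mathbb Q$ (§7). Sections 3–5 prove Theorem A. Section 6 proves Theorem B independently.

## 2. Conventions and quoted results

The letter $E$ denotes a finite elementary abelian $p$-group. We write $H^*E=H^*BE$, and $S(E)$ for the polynomial ring $H^*E/\sqrt0$.

An element is *even* if it is homogeneous and, when $p$ is odd, of even degree. The even elements of a graded-commutative algebra $K$ span a commutative subring $K^{ev}$ with the same $\operatorname{Spec}$.

We write $R/x$ for the cone of $x\in\pi_*R$, and $R/\!/(x_1,\dots,x_n)=\bigotimes R/x_i$. Recall that $x^2$ acts as zero on $R/x$. The thick subcategory generated by a Koszul complex depends only on the radical of the ideal.

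On a spectral space, the *patch topology* is generated by the constructible sets. It is compact Hausdorff. Spectral maps are patch-continuous, so they have patch-closed images.

**(F1) Tensor triangular geometry** [Ba1, Ba2]. For an $E_\infty$-ring $R$, write $\operatorname{Spc}R$ for the spectral space of prime thick ideals of $\operatorname{Perf}R$.

- The sets $Z(M)=\{P:M\notin P\}$ are constructible and form a basis of closed sets.
- $N\in\operatorname{thick}(M)$ if and only if $Z(N)\subseteq Z(M)$.
- A thick ideal disjoint from a multiplicative class of objects lies in a prime disjoint from that class.
- The natural spectral map $\rho$ is defined by $x\in\rho(P)\iff R/x\notin P$.
- $\operatorname{Spc}$ takes filtered colimits of rings to limits [Ga].
- For each prime $P$, finite localization gives an $E_\infty$-$R$-algebra $R_P$ such that, for perfect $M$, we have $M\otimes R_P=0$ if and only if $M\in P$ [Ne2].

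**(F2) Elementary abelian groups.** Theorems A and B hold for $X=BE$ [BCR, BIK1, BIK3].

**(F3) $p$-finite spaces.** A space is *$p$-finite* if it has finitely many components and finitely many nonzero homotopy groups, all finite $p$-groups.

(a) For $p$-finite $X$, the set $[BE,X]$ is finite and equals the set of unstable algebra maps $H^*X\to H^*E$. The space $\operatorname{Map}(BE,X)$ is $p$-finite, with cohomology $T_EH^*X$, where $T_E$ is Lannes' functor [La, Mo].

(b) $C^*$ takes homotopy pullbacks of $p$-finite spaces to pushouts [Dw].

(c) A map of connected $p$-finite spaces is a finite composite of principal fibrations with fibres $K(\mathbb Z/p,n)$, $n\geq0$. Indeed, the image of $\pi_1$ is subnormal, and the map to the corresponding cover is a nilpotent fibration, to which [BK, II.4] applies.

(d) For any $X$, we have $C^*X=\operatorname{colim}C^*X_i$, a filtered colimit over the maps from $X$ to $p$-finite spaces $X_i$. A cofiltered limit of nonempty $p$-finite spaces is nonempty [Mo; Lu, Appendix E].

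We also use a standard lemma (compare [DGI]).

**Lemma 2.1.** *Let $T$ be an augmented $E_\infty$-$k$-algebra with $\pi_{>0}T=0$ and $\pi_0T=k$. Then $-\otimes_Tk$ is conservative on bounded above modules. Every module with finite-dimensional homotopy lies in $\operatorname{thick}(k)$.*

*Proof.* Let $j$ be the top nonzero degree of $M$, and let $\bar T$ be the augmentation ideal. The bar filtration quotients $M\otimes_k(\Sigma\bar T)^{\otimes s}$ have no homotopy above degree $j$. Hence $\pi_jM\to\pi_j(M\otimes_Tk)$ is injective, which proves the first claim. It also gives a map $M\to\Sigma^jk$ that is surjective on homotopy. The second claim follows by induction on dimension. ∎

## 3. The spectrum of an unstable algebra

For an unstable algebra $K$, let $X_K(E)$ be the set of unstable algebra maps $K\to H^*E$. Call $K$ *admissible* if all these sets are finite. Each $\varphi\in X_K(E)$ induces a map $\varphi^\sharp:\operatorname{Spec}S(E)\to\operatorname{Spec}K$.

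**Theorem 3.1.** *Let $K$ be admissible and let $Z\subseteq\operatorname{Spec}K$ be constructible.*

*(a) If every $(\varphi^\sharp)^{-1}Z$ is empty, then $Z$ is empty.*

*(b) If every $(\varphi^\sharp)^{-1}Z$ is closed, then $Z$ is closed.*

Let $\mathcal C$ be the category of pairs $(E,\varphi)$ with $\varphi\in X_K(E)$. A morphism $(E,\varphi)\to(E',\varphi')$ is a homomorphism $\alpha:E'\to E$ with $\varphi'=\alpha^*\varphi$. Then $S:(E,\varphi)\mapsto S(E)$ is a diagram of graded $K^{ev}$-algebras on $\mathcal C$.

For a diagram $A$ of graded vector spaces, let $\Gamma(A)$ be the standard cosimplicial object computing $\lim^i_{\mathcal C}A$, with products formed degreewise. The functor $\Gamma$ is exact.

A subscript "perf" denotes the colimit along Frobenius. We apply it termwise to $\Gamma(A)$ when $A$ is a diagram of commutative algebras or of ideals. The cohomology of $\Gamma(A)_{\rm perf}$ is the colimit of $\lim^iA$ along Frobenius.

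**Lemma 3.2.** *For every finite list $g$ of even elements of $K$, the map*
$$(K^{ev}/(g))_{\rm perf}\longrightarrow\Gamma(S/(g))_{\rm perf}$$
*is a quasi-isomorphism.*

*Proof.* **The empty list.** We use the theory of Henn–Lannes–Schwartz [HLS]. Let $\mathcal F$ be the category of functors from finite-dimensional $k$-vector spaces to $k$-vector spaces. The functor $fM=(E\mapsto(T_EM)^0)$ from unstable modules to $\mathcal F$ is exact. Its right adjoint is given by $(rF)^n=\operatorname{Hom}_{\mathcal F}(H_n,F)$, where $H_n(E)=H_n(BE)$.

The unit $M\to rfM$ has nilpotent kernel and cokernel. Nilpotent modules form a Serre class. In a nilpotent module, each even element is killed by an iterate of the top Steenrod operation $P_0$, which on unstable algebras is the $p$th power.

Choose an injective resolution $K\to I^\bullet$ of unstable modules. By [LS], each $I^j$ is a summand of a direct sum of modules $H^*V\otimes J(n)$, with $V$ elementary abelian and $J(n)$ a Brown–Gitler module. The functor $f$ sends such a module to zero if $n>0$, and to the injective functor $k^{\operatorname{Hom}(-,V)}$ if $n=0$. Direct sums of injectives in $\mathcal F$ are injective, because $\mathcal F$ is locally Noetherian [PS, SS].

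So $fI^\bullet$ is an injective resolution of $fK$, which is $k^{X_K}$ by [La]. Therefore
$$H^i(rfI^\bullet)^n=\operatorname{Ext}^i_{\mathcal F}(H_n,k^{X_K})=\lim\nolimits^i_{\mathcal C}H^nE.$$
The second equality holds because the standard complexes computing the two sides coincide. Both equalities respect Steenrod operations.

Comparing $I^\bullet$ with $rfI^\bullet$ shows that $\lim^iH^*E$ is nilpotent for $i>0$, and that $K\to\lim H^*E$ has nilpotent kernel and cokernel. Finally, Frobenius kills the kernel of $(H^*E)^{ev}\to S(E)$. This proves the case of the empty list.

**Adding one element.** Suppose that $A$ is a diagram of graded $D$-algebras with $D_{\rm perf}\simeq\Gamma(A)_{\rm perf}$, and let $g\in D$ be homogeneous. Define
$$\theta:gA\to A,\qquad \theta(ga)=g^{p-1}a^p.$$
This is well defined, since $ga=0$ implies $g^{p-1}a^p=0$. It is additive and natural. On $gA$, the Frobenius $\mathrm{Fr}$ satisfies
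$$\mathrm{Fr}^{e+1}=g^{p^e}\circ\mathrm{Fr}^e\circ\theta,$$
where $g^{p^e}$ is viewed as a map $A\to gA$.

It follows that Frobenius is locally nilpotent on $\lim^i(gA)$ for $i>0$. For $c\in\lim(gA)$ we have $c^p=g\theta(c)$, so $H^0(\Gamma(gA)_{\rm perf})$ is the radical of $gD_{\rm perf}$. The long exact sequence now gives $(D/g)_{\rm perf}\simeq\Gamma(A/gA)_{\rm perf}$. ∎

**Lemma 3.3.** *Given $m$ and $d$, there is an integer $N\geq 1$ with the following property. In a polynomial ring over $k$ in any finite number of variables, let $I,I'$ each be generated by at most $m$ forms of degree at most $d$. Let $h,h'$ be forms of degree at most $d$. If $h'\in\sqrt{(I:h^\infty)+I'}$, then*
$$(hh')^N\in I+h^NI'.$$

*Proof.* By faithful flatness we may work over $\bar k$. Ananyan and Hochster [AH, Theorems D(b) and E(c)] give two bounds that depend only on the number and degrees of the given polynomials. The first bounds an exponent $b$ with $(\sqrt Q)^b\subseteq Q$ for all components $Q$ of some primary decomposition. The second bounds the number and degrees of generators of a saturation.

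Hence $I:h^\infty=I:h^b$ and $h'^c\in(I:h^b)+I'$, with $b,c$ bounded in terms of $m,d$. Take $N\geq b,c$. ∎

*Proof of Theorem 3.1.* (a) We may assume that $Z=V(g)\setminus V(h')$, with $g$ a finite list. Lemma 3.3, with $h=1$ and $I'=0$, shows that a single power of $h'$ vanishes throughout the diagram $S/(g)$. By Lemma 3.2, $h'$ is nilpotent in $K^{ev}/(g)$. So $Z$ is empty.

(b) Express $Z$ by a Boolean formula in the vanishing of even elements $c_1,\dots,c_r$. Suppose $Z$ is not closed. Then there are primes $\mathfrak p\subset\mathfrak p'$ with $\mathfrak p\in Z$ and $\mathfrak p'\notin Z$.

We first reduce to a rank one valuation, as in the arc topology of [BM]. Forget the grading, and choose a valuation ring $O$ of the fraction field of $K^{ev}/\mathfrak p$ centred at $\mathfrak p'$. Along the chain of primes of $O$, the vanishing pattern of the $c_i$ changes only finitely often. Each change occurs between consecutive primes $\bigcap_nc_i^nO\subset\sqrt{c_iO}$. At one such change the formula passes from true to false.

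The corresponding rank one subquotient of $O$ gives a valuation $v:K^{ev}\to[0,\infty]$. Let $g$ list the $c_i$ with $v(c_i)=\infty$, and let $h$ be the product of the others. Let $g'=(g'_1,\dots,g'_b)$ list the $c_i$ with $v(c_i)>0$, and let $h'$ be the product of the others. Then
$$V(g)\setminus V(h)\subseteq Z,\qquad Z\cap V(g')\subseteq V(h'),\qquad v(h)<\infty,\qquad v(h')=0.$$

In each $\operatorname{Spec}S(E)$, the preimage of $Z$ is closed, so it contains $V((g):h^\infty)$. By Lemma 3.3 there is one $N$ such that $(hh')^N\in(g)+h^N(g')$ at every object of $\mathcal C$. Put
$$D=K^{ev}/(g),\qquad A=S/(g),\qquad\bar A=A/\operatorname{ann}(h^N).$$
Then $h'^N\in(g')\bar A$ at every object.

Let $\mathrm{Kos}$ be the algebraic Koszul complex of $g'$ over $D$. The $b+1$ homology diagrams of $\mathrm{Kos}\otimes\bar A$ are killed by $h'^N$. So $w=h'^{N(b+1)}$ kills the cohomology of $\mathrm{Kos}\otimes\Gamma(\bar A)$. In particular, $w$ lies in the kernel of
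$$D_{\rm perf}/(g')=H^0(\mathrm{Kos}\otimes D_{\rm perf})\longrightarrow H^0(\mathrm{Kos}\otimes\Gamma(\bar A)_{\rm perf}).$$

By Lemma 3.2, this kernel is a quotient of $H^0(\mathrm{Kos}\otimes\Gamma(\operatorname{ann}(h^N))_{\rm perf})$. The terms of $\Gamma(\operatorname{ann}(h^N))_{\rm perf}$ are ideals in reduced rings, and so are killed by $h^{1/p^e}$ for every $e$. Thus $h^{1/p^e}w\in(g')D_{\rm perf}$ for every $e$.

The valuation $v$ extends to $D_{\rm perf}$. We obtain $v(h)/p^e\geq\min_iv(g'_i)>0$ for all $e$, a contradiction. ∎

**Corollary 3.4.** *Let $K\to L$ be a map of admissible algebras such that every $X_L(E)\to X_K(E)$ is surjective. Then $\operatorname{Spec}L\to\operatorname{Spec}K$ is surjective.*

*Proof.* The image is patch-closed. It contains the image of every $\varphi^\sharp$, so it is patch-dense by Theorem 3.1(a). ∎

## 4. Lifting tensor triangular primes

### Products

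**Proposition 4.1.** *Let $R_1,R_2$ be $E_\infty$-$k$-algebras and let $P_i\in\operatorname{Spc}R_i$. Let $\mathfrak r\in\operatorname{Spec}(\pi_*R_1\otimes_k\pi_*R_2)$ lie over both $\rho(P_i)$. Then some $Q\in\operatorname{Spc}(R_1\otimes_kR_2)$ lies over both $P_i$ and has $\rho(Q)=\mathfrak r$.*

*Proof.* Put $R'=(R_1)_{P_1}\otimes_k(R_2)_{P_2}$. Fix perfect modules $M_i\notin P_i$ and finitely generated graded subalgebras $A_i\subseteq(\pi_*R_i)^{ev}$. Let $M$ be the base change of $M_1\otimes_kM_2$ to $R'$, and put $\mathfrak r_0=\mathfrak r\cap(A_1\otimes A_2)$.

It suffices to find $Q'\in Z(M)$ such that $\rho(Q')$ contracts to $\mathfrak r_0$. Indeed, as the choices vary, these conditions define a filtered family of patch-closed subsets of $\operatorname{Spc}R'$. A point in their intersection maps to the required $Q$.

Let $\mathfrak p_i=\rho(P_i)\cap A_i$, with graded residue field $\kappa_i$. Replace $M_i$ by $M_i\otimes R_i/\!/\mathfrak p_i$, which is still outside $P_i$. Then $U_i=\pi_*(M_i\otimes(R_i)_{P_i})$ is a nonzero $(A_i)_{\mathfrak p_i}$-module killed by a power of $\mathfrak p_i$. So it has a finite filtration by graded $\kappa_i$-vector spaces.

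Since $k$ is perfect, $L=(\kappa_1\otimes_k\kappa_2)_{\mathfrak r_0}$ is a regular Noetherian graded-local ring. Choose a list $t$ of homogeneous elements of $\mathfrak r_0$ that form a regular system of parameters of $L$. The module $(U_1\otimes U_2)_{\mathfrak r_0}$ has a finite filtration with nonzero free $L$-modules as quotients. Hence $t$ is regular on it, with nonzero quotient.

It follows that $(M\otimes R'/\!/t)_{\mathfrak r_0}$ is a nonzero perfect $R'_{\mathfrak r_0}$-module. Choose a prime in its Balmer support, and let $Q'$ be its image in $\operatorname{Spc}R'$. The contraction of $\rho(Q')$ lies in $\mathfrak r_0$ and contains $\mathfrak p_1$, $\mathfrak p_2$ and $t$. So it equals $\mathfrak r_0$. ∎

### Principal fibrations

For $x\in\pi_*C$, let $\eta_x:C\to C/x$ be the canonical map. For $j<p$, the symmetric power $\operatorname{Sym}^jV$ is the summand of $V^{\otimes j}$ cut out by the symmetrizing idempotent.

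The next lemma controls the tensor powers of $\eta_x$. The module $W$ in it is modelled on the Steinberg modules of $SL_2$.

**Lemma 4.2.** *Let $C$ be an $E_\infty$-$k$-algebra, $x\in\pi_{<0}C$, and $n\geq1$. There are a perfect module $W$ and classes $x',y_1,\dots,y_r\in\pi_{<0}C$ such that:*

*(i) $W\otimes\eta_{x'}$ factors through $W\otimes\eta_x^{\otimes n}$;*

*(ii) $C/\!/(y_1,\dots,y_r)\in\operatorname{thick}(W)$.*

*Proof.* Write $|x|=d-1$, so $d\le0$. By base change, it suffices to treat the free $E_\infty$-$k$-algebra $F$ on $x$. Give $x$ weight one and work with weight-graded modules. Call $M\otimes_Fk$ the *reduction* of $M$. A module whose weights are bounded below has a cell structure indexed by a basis of the homotopy of its reduction.

Suppose first that $p$ is odd and $|x|$ is even. Then $V=F/x$ has one even cell and one odd cell. The map $V\to\operatorname{Sym}^2V$ given by multiplication with $\eta_x$ is an equivalence, as one sees on reductions. So $\eta_x$ factors through $\eta_x^{\otimes2}$, and hence through every $\eta_x^{\otimes n}$. Take $W=F$, $x'=x$ and $r=0$.

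In the remaining cases, $p=2$ or $d$ is even. Let $A\to F$ be the map from the free $E_2$-algebra on $x$. By Cohen's calculation [Co],
$$\pi_*A=\begin{cases}k[z_0,z_1,\dots]&p=2,\\ \Lambda(z_0,z_1,\dots)\otimes k[\beta z_1,\beta z_2,\dots]&p\text{ odd}.\end{cases}$$
Here $z_0=x$, and $z_i$ has weight $p^i$ and degree $p^id-1<0$. The calculation holds in negative degrees too, since up to regrading it depends only on the parity of $d$.

The module $J=F\otimes_Ak$ is an associative $F$-algebra. Its reduction is the bar construction $k\otimes_Ak$, which is the free associative algebra $k[u]$ on a class of weight one and degree $d$.

Put $V_i=F/z_i$. The map $A/z_i\to k$ induces a map $V_i\to J$ extending the unit. On reductions, it sends the top cell to a nonzero multiple of $u^{p^i}$. To see this, consider the spectral sequence
$$\operatorname{Tor}^{\pi_*A}(k,k)\Rightarrow k[u].$$
Every class of weight $w$ has total degree at most $wd$. The permanent cycle $[z_i]$ attains this bound, so it is not a boundary.

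Choose $q=p^r\geq n$, and put
$$W_i=\operatorname{Sym}^{p-1}V_i,\qquad W=W_0\otimes\dots\otimes W_{r-1},\qquad x'=z_r.$$
Multiplication in $J$ gives a map $\mu:W\otimes V_r\to J$. On reductions, $\mu$ is an isomorphism onto the span of $1,u,\dots,u^{2q-1}$. So its cofibre lies in weights at least $2q$.

The module $W\otimes V_0^{\otimes n}$ has cells of weight at most $q-1+n<2q$. Its multiplication map to $J$ therefore lifts to a map
$$\psi:W\otimes V_0^{\otimes n}\to W\otimes V_r.$$
The maps $\psi\circ(W\otimes\eta_x^{\otimes n})$ and $W\otimes\eta_{x'}$ agree after composition with $\mu$. Since $W$ also has cells of weight less than $2q$, they are homotopic. This proves (i).

For (ii), it suffices to find in each $\operatorname{thick}(W_i)$ the cone of a class of negative degree. If $p=2$, then $W_i=F/z_i$ already is one.

If $p$ is odd, put $e=p^id$ and suppress weight shifts. Consider the map $V_i\to\Sigma^eF\to\Sigma^eV_i$. Summing it over the tensor factors gives $\delta:W_i\to\Sigma^eW_i$. The reduction of $W_i$ has a basis $b_0,\dots,b_{p-1}$, where $b_j$ is the sum of the tensors with exactly $j$ top cells. We have $\delta b_0=0$ and $\delta b_j=(p-j)b_{j-1}$ for $j\geq1$. So the fibre of $\delta$ has just two cells, in degrees $0$ and $pe-1$. It is the cone of a class of degree $pe-2<0$. ∎

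**Proposition 4.3.** *Let $G=K(\mathbb Z/p,n)$ with $n\geq0$, and let $C=C^*BG$. Let $R$ be an $E_\infty$-$C$-algebra. If $P\in\operatorname{Spc}R$ and $\rho(P)$ contains the image of $H^{>0}BG$, then $P$ lifts to $\operatorname{Spc}(R\otimes_Ck)$.*

*Proof.* We use an elementary form of Balmer's homological residue fields [Ba3]. Call a family of maps from the unit to perfect modules *consistent* if no finite tensor product of its members, repetitions allowed, is zero. Let $\mathcal P$ consist of the maps
$$c_M:R\to M\otimes M^\vee\quad(M\notin P),\qquad s_N:R\to\operatorname{cone}(N\otimes N^\vee\to R)\quad(N\in P).$$
This family is consistent. Over $R_P$, the $s_N$ become equivalences, and any product of the $c_M$ becomes the coevaluation of a nonzero object.

**Step 1: it suffices that $\mathcal P$ stay consistent over $R'=R\otimes_Ck$.** Suppose $P$ does not lift. By (F1), there are $M\notin P$ and $N\in P$ with $M\otimes R'\in\operatorname{thick}(N\otimes R')$. We have $s_N\otimes N=0$, and the objects on which a map is tensor-nilpotent form a thick ideal. So $s_N^{\otimes a}\otimes c_M$ vanishes over $R'$ for some $a$.

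**Step 2: $\mathcal P\cup\{\eta_x:x\in H^{>0}BG\}$ is consistent over $R$.** Consistency is a condition on finite subfamilies, so we may adjoin the $\eta_x$ one at a time. Suppose $\alpha$ is a product of members of a consistent family containing $\mathcal P$, and that $\alpha\otimes\eta_x^{\otimes a}=0$.

Apply Lemma 4.2 over $C$ and base change to $R$. This gives $\alpha\otimes W\otimes\eta_{x'}=0$, so $\alpha\otimes W$ is divisible by $x'$. Hence $\alpha^{\otimes2}\otimes M=0$, where $M=W\otimes W\otimes R/x'$.

The classes $x'$ and $y_i$ lie in $\rho(P)$, so $M\notin P$. Then $\alpha^{\otimes2}\otimes c_M=0$ contradicts consistency.

**Step 3: decomposing the $C$-module $k$.** Let $\sigma:H^{*+1}BG\to H^*G$ be the cohomology suspension. There are classes $x_1,x_2,\ldots\in H^{>0}BG$ such that the monomials
$$\prod\sigma(x_i)^{e_i},\qquad0\le e_i\le m_i,$$
form a basis of $H^*G$. Here $m_i=p-1$ if $\sigma(x_i)$ is even, and $m_i=1$ otherwise. For $n\geq1$ this follows from the Cartan–Serre calculation: take the odd generators and the iterated $p$th powers of the even generators, all of which are Steenrod operations on the fundamental class. For $n=0$, use $H^0G=k[u]/(u^p-u)$.

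Extend the augmentation to maps $C/x_i\to k$, and multiply them to get
$$\operatorname{colim}_s\ \bigotimes_{i\le s}\operatorname{Sym}^{m_i}(C/x_i)\longrightarrow k.$$
We have $k\otimes_Ck=C^*G$, and the image of $(C/x_i)\otimes_Ck$ in its homotopy is spanned by $1$ and $\sigma(x_i)$. So the displayed map becomes an equivalence after $-\otimes_Ck$. Both sides are bounded above, so it is an equivalence by Lemma 2.1.

Now suppose that a product $\alpha$ of members of $\mathcal P$ vanishes over $R'$. Then $\alpha\otimes(R\to R')=0$. By compactness of $R$, this holds at a finite stage of the colimit. Including the symmetric powers into the tensor powers gives $\alpha\otimes\bigotimes_{i\le s}\eta_{x_i}^{\otimes m_i}=0$. This contradicts Step 2. ∎

## 5. Proof of Theorem A

By (F1) and (F3d), it suffices to prove that $\rho$ is a homeomorphism for $p$-finite spaces. Write $\operatorname{Spc}X$ for $\operatorname{Spc}C^*X$. For $p$-finite $X$, the algebra $H^*X$ is admissible, and every $\varphi:H^*X\to H^*E$ comes from a map $BE\to X$.

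**Surjectivity.** The image of $\rho$ is patch-closed. By naturality and (F2), it contains the image of every $\varphi^\sharp$. So it is everything, by Theorem 3.1(a).

**A lifting property.** We claim that every map $Y\to X$ of connected $p$-finite spaces satisfies:

> (L) If $P\in\operatorname{Spc}X$ and $\mathfrak q\in\operatorname{Spec}H^*Y$ lies over $\rho(P)$, then some $Q\in\operatorname{Spc}Y$ lies over $P$ and has $\rho(Q)=\mathfrak q$.

Property (L) is preserved by composition. By (F3c), we may assume that $Y\to X$ is principal with fibre $G=K(\mathbb Z/p,n)$. Then $C^*Y=C^*X\otimes_{C^*BG}k$.

The image of $H^{>0}BG$ dies in $H^*Y$, so it lies in $\rho(P)$. Proposition 4.3 gives some $P'\in\operatorname{Spc}Y$ over $P$. We now use the action of $G$ to move $P'$.

Both $\rho(P')$ and $\mathfrak q$ lie over $\rho(P)$. So some prime of $H^*Y\otimes_{H^*X}H^*Y$ lies over this pair. The map
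$$[BE,Y\times_XY]\to[BE,Y]\times_{[BE,X]}[BE,Y]$$
is surjective for every $E$. By (F3a) and Corollary 3.4, there is therefore a prime $\mathfrak r$ of $H^*(Y\times_XY)$ over $(\rho(P'),\mathfrak q)$.

Identify $Y\times_XY$ with $Y\times G$, compatibly with the first projections. By surjectivity of $\rho$ for $G$, the contraction of $\mathfrak r$ to $H^*G$ comes from a point of $\operatorname{Spc}G$. Proposition 4.1 now gives $Q'\in\operatorname{Spc}(Y\times_XY)$ with first projection $P'$ and with $\rho(Q')=\mathfrak r$.

Let $Q$ be the second projection of $Q'$. Then $\rho(Q)=\mathfrak q$. Also $Q$ lies over $P$, because the two maps $Y\times_XY\to X$ are homotopic. This proves (L).

**Injectivity.** We may assume that $X$ is connected. Suppose $\rho(P_1)=\rho(P_2)=\mathfrak p$. Let $\mathfrak r\in\operatorname{Spec}H^*(X\times X)$ be the image of $\mathfrak p$ under the diagonal. Proposition 4.1 gives $Q\in\operatorname{Spc}(X\times X)$ with projections $P_1,P_2$ and with $\rho(Q)=\mathfrak r$. By (L) for the diagonal, $Q$ is the image of some $P\in\operatorname{Spc}X$. Hence $P_1=P=P_2$.

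**Closedness.** The bijection $\rho$ is a homeomorphism for the patch topologies. So $\rho(Z(M))$ is constructible for each perfect $M$. By naturality and bijectivity, its preimage under $\varphi^\sharp$ is $\rho(Z(M\otimes_{C^*X}C^*BE))$, which is closed by (F2). Theorem 3.1(b) shows that $\rho(Z(M))$ is closed. The sets $Z(M)$ form a basis of closed sets, so $\rho$ is a homeomorphism.

**The remaining statements.** Let $X$ now be arbitrary, and put $R=C^*X$. The set $\rho(Z(M))$ is closed with quasi-compact complement. So it equals $V(x)$ for a finite list $x$, and $\operatorname{thick}(M)=\operatorname{thick}(R/\!/x)$. In particular $\operatorname{Supp}M\subseteq V(x)$.

Conversely, if $M_{\mathfrak p}=0$, then some homogeneous $s\notin\mathfrak p$ kills $\mathrm{id}_M$. Then $M$ is a retract of $M\otimes R/s$, so $V(x)\subseteq V(s)$ and $\mathfrak p\notin V(x)$. Hence $\operatorname{Supp}M=\rho(Z(M))$, and statements (1)–(3) follow from (F1). ∎

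## 6. Proof of Theorem B

Let $R=C^*X$ and suppose that $H=H^*X$ is Noetherian. Then $X$ has finitely many components, so we may assume that it is connected.

### A slice theorem

Fix an unstable algebra map $\varphi:H\to\Lambda=H^*E$, and put $C=C^*BE$. Let $e\in\Lambda$ be the product of the nonzero classes in $H^1E$ if $p=2$, and the product of their Bocksteins if $p$ is odd.

Write $R=\operatorname{colim}C^*X_i$ as in (F3d). The map $\varphi$ selects compatible components $Z_i\subseteq\operatorname{Map}(BE,X_i)$. Put $T=\operatorname{colim}C^*Z_i$. Its homotopy ring $T_*$ is the component of $T_EH$ at $\varphi$. It is connected, and we write $\mathfrak m$ for its augmentation ideal.

A point of $\lim Z_i$ augments $T$. Evaluation then gives maps of $C$-algebras
$$\mathcal A:=C\otimes_kR\xrightarrow{\ \Phi\ }C\otimes_kT\longrightarrow C,$$
and the resulting map $R\to C$ realizes $\varphi$. Put $A=\pi_*\mathcal A=\Lambda\otimes H$ and $J=\ker(A\to\Lambda)$. Choose a finite list $j$ of even elements of $J$ that generate it up to radical.

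**Proposition 6.1.** *As $\mathcal A[1/e]$-modules, $(\mathcal A/\!/j)[1/e]\in\operatorname{thick}(C[1/e])$.*

*Proof.* We use Lannes' functor $\operatorname{Fix}$ on unstable $\Lambda$-modules, the left adjoint of $N\mapsto\Lambda\otimes N$. It is exact, it takes $\otimes_\Lambda$ to $\otimes_k$, and $\operatorname{Fix}(\Lambda\otimes N)=T_EN$ [La, §4]. We also use the localization theorem of Dwyer–Wilkerson [DW], stated in these terms: if $M$ is finitely generated over $\Lambda$, then the unit $M\to\Lambda\otimes\operatorname{Fix}M$ becomes an isomorphism on inverting $e$.

By exactness, $\operatorname{Fix}J$ is the kernel of the map $T_EH\to k$ adjoint to $\varphi$. Exactness and compatibility with tensor products then give $\operatorname{Fix}(A/J^n)=T_*/\mathfrak m^n$. Since $A$ is Noetherian, each $A/J^n$ is finitely generated over $\Lambda$. So $\Phi$ induces isomorphisms
$$(A/J^n)[1/e]\ \cong\ \Lambda[1/e]\otimes T_*/\mathfrak m^n\qquad(n\geq1).\tag{$*$}$$

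The case $n=2$ shows that $\mathfrak m/\mathfrak m^2$ is finite-dimensional. So $T_*$ is Noetherian. Choose a finite list $y$ of even elements generating $\mathfrak m$ up to radical.

Let $\widehat{\mathcal A}$ be the $j$-completion of $\mathcal A[1/e]$, and let $\widehat{\mathcal D}$ be the $y$-completion of $C[1/e]\otimes_kT$. The homotopy rings before completion are Noetherian, so those after completion are the ordinary graded adic completions. Since $\Phi(J)\subseteq\Lambda\otimes\mathfrak m$, the map $\Phi$ induces $\widehat{\mathcal A}\to\widehat{\mathcal D}$. It is an equivalence by $(*)$. Therefore
$$(\mathcal A/\!/j)[1/e]\simeq\widehat{\mathcal D}/\!/j.$$

By $(*)$, the lists $j$ and $y$ generate ideals with the same radical in $\pi_*\widehat{\mathcal D}$. So $\widehat{\mathcal D}/\!/j$ lies in the thick subcategory generated by
$$\widehat{\mathcal D}/\!/y\simeq C[1/e]\otimes_k(T/\!/y).$$
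Finally, $T/\!/y$ has finite-dimensional homotopy, so it lies in $\operatorname{thick}_T(k)$ by Lemma 2.1. Restricting scalars along $\Phi$ proves the claim. ∎

### Koszul objects come from elementary abelian groups

Let $\mathfrak p\in\operatorname{Spec}H$. By Rector's form of Quillen stratification [Re, HLS], we have $\mathfrak p=\varphi^{-1}\mathfrak q$ for some finite unstable algebra map $\varphi:H\to H^*E$ and some prime $\mathfrak q$. Choose $E$ of minimal rank. Then $e\notin\mathfrak q$, since otherwise $\mathfrak q$ would come from a subgroup of index $p$. We keep the notation above for this $\varphi$.

**Proposition 6.2.** *The $R$-module $K_{\mathfrak p}=(R/\!/\mathfrak p)_{\mathfrak p}$ lies in the thick subcategory of $R$-modules generated by $K_{\mathfrak q}=(C/\!/\mathfrak q)_{\mathfrak q}$.*

*Proof.* Let $\mathfrak r=J+\mathfrak qA$ be the preimage of $\mathfrak q$ in $A$. It contracts to $\mathfrak p$ in $H$.

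Since $\varphi$ is finite, each polynomial generator $x_i$ of $\Lambda$ satisfies a homogeneous monic equation with coefficients in $H^{ev}$. View these equations as elements $t_i\in J\subseteq\Lambda\otimes H$. They form a regular sequence, and $A/(t)$ is a finite free $H$-module. Put
$$N=(\mathcal A/\!/t)_{\mathfrak r}\otimes_RK_{\mathfrak p}.$$

Since $(A/t)_{\mathfrak r}$ is flat over $H$, we have $\pi_*N=(A/t)_{\mathfrak r}\otimes_H\pi_*K_{\mathfrak p}$. Choose $n$ such that $\mathfrak p^n$ kills $\pi_*K_{\mathfrak p}$. The module $(A/t)_{\mathfrak r}/\mathfrak p^n$ is nonzero, and it is flat over the graded Artinian local ring $H_{\mathfrak p}/\mathfrak p^n$. So it is free. Lifting a basis exhibits $N$ as a nonempty direct sum of shifts of $K_{\mathfrak p}$.

Since $A/(t)$ is finite over $H$, the prime $\mathfrak r$ is minimal over $(t,\mathfrak p)$. Hence $N=\mathcal A_{\mathfrak r}/\!/(t,\mathfrak p)$ lies in the thick subcategory generated by $\mathcal A_{\mathfrak r}/\!/(j,\mathfrak q)$.

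As $e\notin\mathfrak r$, we may localize Proposition 6.1 at $\mathfrak r$ and tensor with the Koszul complex of $\mathfrak q$. This gives $\mathcal A_{\mathfrak r}/\!/(j,\mathfrak q)\in\operatorname{thick}(K_{\mathfrak q})$. Restricting scalars to $R$ finishes the proof. ∎

### Conclusion

By the local-to-global principles of [BIK2, BIK3], parts (a) and (b) of Theorem B reduce to two minimality statements for each $\mathfrak p$:

1. If $K_{\mathfrak p}\otimes_RM\neq0$, then $K_{\mathfrak p}\in\operatorname{Loc}(M)$.
2. If $\operatorname{Hom}_R(K_{\mathfrak p},M)\neq0$, then $\operatorname{Hom}_R(K_{\mathfrak p},N)\in\operatorname{Coloc}(M)$ for every $N$.

Since $R$ generates its module category, localizing subcategories are closed under $L\otimes_R-$ for every $L$. Likewise, colocalizing subcategories are closed under $\operatorname{Hom}_R(L,-)$.

For (1), Proposition 6.2 gives $K_{\mathfrak q}\otimes_RM\neq0$. This is a $C$-module with support $\{\mathfrak q\}$. By (F2) it builds $K_{\mathfrak q}$ over $C$, and hence over $R$. Using Proposition 6.2 again,
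$$K_{\mathfrak p}\in\operatorname{Loc}(K_{\mathfrak q})\subseteq\operatorname{Loc}(K_{\mathfrak q}\otimes_RM)\subseteq\operatorname{Loc}(M).$$

For (2), Proposition 6.2 gives $\operatorname{Hom}_R(K_{\mathfrak q},M)\neq0$. This $C$-module has cosupport $\{\mathfrak q\}$, and every $\operatorname{Hom}_R(K_{\mathfrak q},N)$ has cosupport contained in $\{\mathfrak q\}$. By (F2) and restriction of scalars, $\operatorname{Hom}_R(K_{\mathfrak q},N)\in\operatorname{Coloc}(M)$. Proposition 6.2 now gives $\operatorname{Hom}_R(K_{\mathfrak p},N)\in\operatorname{Coloc}(M)$.

For (c), a nonzero module $M$ has nonempty support and cosupport. The two nonvanishing statements above show that $C\otimes_RM\ne0$ for some finite $\varphi$, and that $\operatorname{Hom}_R(C,M)\neq0$ for some finite $\varphi$. ∎

## 7. Fibre products, and failure over $\mathbb Q$

*Proof of Corollary C.* Clearly $I(Y_1)+I(Y_2)\subseteq I(Y_1\times_XY_2)$.

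Suppose first that $\pi_1X$ acts on the cohomology of both fibres through a $p$-group. Then the local systems of fibrewise cochains lie in the thick subcategory generated by the constant system. On that subcategory, global sections give a symmetric monoidal equivalence to $\operatorname{Perf}C^*X$. So each $C^*Y_i$ is perfect, and
$$C^*(Y_1\times_XY_2)\simeq C^*Y_1\otimes_{C^*X}C^*Y_2.$$
Since $H^*Y$ is a unital $H^*X$-algebra, $\operatorname{Supp}C^*Y=V(I(Y))$. Theorem A(3) gives the result.

In general, $\pi_1X$ acts through a finite group. A Sylow $p$-subgroup determines a finite cover $X'\to X$ of degree prime to $p$, to which the first case applies. Let $x\in I(Y_1\times_XY_2)$ be homogeneous. On $X'$ we have $x^n=a_1+a_2$ for some $n$, where $a_i$ dies on $X'\times_XY_i$. The transfer commutes with base change, so the transfer of $a_i$ lies in $I(Y_i)$. Hence $x^n\in I(Y_1)+I(Y_2)$. ∎

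**The rational counterexample.** Let $X$ be the simply connected rational space with Sullivan model
$$\Lambda(a,b,x,u,w),\qquad|a|=|b|=2,\quad|x|=3,\quad|u|=|w|=4,$$
where $du=xa$, $dw=xb$, and $a,b,x$ are cocycles.

Its even cohomology is the kernel of $a\partial_u+b\partial_w$ on $\mathbb Q[a,b,u,w]$. By classical invariant theory this is the polynomial ring $\mathbb Q[a,b,\Delta]$, where $\Delta=aw-bu$.

Let $Y_1,Y_2$ be the rational circle bundles with Euler classes $a,b$. The Gysin sequence gives $I(Y_1)=(a)$ and $I(Y_2)=(b)$. The class $\Delta$ dies on $Y_1\times_XY_2$, whose model is obtained by setting $a=b=0$. But no power of $\Delta$ lies in $(a,b)$. So Corollary C and Theorem A fail rationally.
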